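# The classification of simple Lie algebras in characteristic two is wild

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of characteristic 2, we attach to every finite-dimensional algebra $A$ a finite-dimensional simple Lie algebra that determines $A$ up to isomorphism. Hence the classification of simple Lie algebras in characteristic 2 is wild. Every linear algebraic group is the automorphism group of a simple Lie algebra modulo a connected solvable normal subgroup. We also give an infinite family of counterexamples to the Zassenhaus conjecture in characteristic 2.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic 2 and all algebras are finite-dimensional. An *algebra* is a vector space with an arbitrary bilinear product. Algebraic groups are identified with their groups of $k$-points.

### Known results

Over algebraically closed fields of characteristic $p>3$, the simple Lie algebras were classified by Block, Wilson, Strade and Premet [PS]. The differential forms defining the algebras of Cartan type have explicit normal forms; see [Sk].

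In characteristics 2 and 3 the classification is open. A conjectural programme proceeds by prolonging, deforming, and selecting the non-isomorphic deformations [BGLL, §§1.2–1.3], [BGLLS]. Many examples peculiar to characteristic 2 are known. They include non-alternating Hamiltonian algebras [KKC], a two-parameter family of dimension 15 [GGRZ], and algebras found by computer search [CSS], [EM]. To my knowledge, the problem was not known to be wild in any characteristic.

Zassenhaus conjectured, in analogy with Schreier's conjecture, that $\operatorname{Out}(L)=\operatorname{Der}(L)/\operatorname{ad}L$ is solvable for simple $L$. For $p>3$ this follows from the classification. Burde, Moens and Páez-Guillán [BMP] found an infinite family of counterexamples for $p=3$. For $p=2$ they record one counterexample, of dimension 26 and known since 1955, and report an unsuccessful search for an infinite family.

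### New results

**Theorem A.** To every algebra $A$ of dimension $d\ge1$ over $k$ one can attach a simple Lie algebra $L_A$, whose dimension depends only on $d$, with the following properties.

1. $L_A\cong L_{A'}$ if and only if $A\cong A'$.
2. There is a surjective homomorphism of algebraic groups $\operatorname{Aut}L_A\to\operatorname{Aut}A$ with connected solvable kernel.
3. The structure constants of $L_A$ are affine-linear functions over $\mathbb F_2$ of the squares of the structure constants of $A$.

**Corollary B.**

1. The classification of simple Lie algebras over $k$ is wild: it contains the classification of pairs of matrices up to simultaneous similarity. The same holds for simple finite group schemes over $k$.
2. Every linear algebraic group over $k$ is the quotient of $\operatorname{Aut}L$ by a connected solvable normal subgroup, for some simple Lie algebra $L$. In particular, every finite group occurs as $\operatorname{Aut}L/(\operatorname{Aut}L)^\circ$.

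In characteristic 0 this last group is trivial, $\mathbb Z/2$ or $S_3$. So the analogue of Schreier's conjecture for automorphisms fails completely in characteristic 2.

These results come from one explicit family. Let $V$ have a symplectic basis $x_1,\dots,x_n,y_1,\dots,y_n$, and put
$$O=\Lambda V=k[x_i,y_i]/(x_i^2,y_i^2),\qquad \Delta=\sum_i\partial_{x_i}\partial_{y_i}.$$
Let $S\subset O$ be spanned by the $2^n$ monomials $z_1\cdots z_n$ with $z_i\in\{x_i,y_i\}$. Then $S\cong\ker\Delta/\Delta O$. The similitude group $\operatorname{GSp}(V)$ therefore acts on $S$, and we write this action as $g*s$. As an $\operatorname{Sp}(V)$-module, $S$ is the spin module [Go].

**Theorem C.** Let $n\ge4$ and $0\ne s\in S$. The space $\Delta O$, with bracket
$$[a,b]=\Delta\big((1+s)ab\big),$$
is a simple Lie algebra $L(s)$ of dimension $2^{n-1}(2^n-1)$. Moreover:

1. For nonzero $s,s'$, we have $L(s)\cong L(s')$ if and only if $s'\in\operatorname{GSp}(V)*s$.
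2. There is a surjective homomorphism $\operatorname{Aut}L(s)\to\operatorname{Stab}_{\operatorname{GSp}(V)}(s)$ with connected unipotent kernel.

**Corollary D.** Let $n\ge 7$, $N=2^{n-1}(2^n-1)$ and $e=2^n-2n^2-n-1$, so that $e\sim\sqrt{2N}$. The isomorphism classes of simple Lie algebras of dimension $N$ depend on at least $e$ parameters. For even $q$, there are at least $q^e$ non-isomorphic absolutely simple Lie algebras of dimension $N$ over $\mathbb F_q$.

Finally, an independent construction gives infinitely many counterexamples to the Zassenhaus conjecture in characteristic 2.

**Theorem E.** For every $m\ge5$ there is a simple Lie algebra over $k$ of dimension $2^m-6$ whose outer derivation algebra contains the simple Lie algebra $\mathfrak{sl}_3(k)$.

### Sources of ideas

The non-simple algebra $L(0)$ is a characteristic 2 version of the special odd Hamiltonian superalgebra; compare [KL]. In characteristic 0, Cheng and Kac [CK] found a simple filtered deformation of that superalgebra. Our construction is analogous, but has a whole spin module of parameters. Recovering a function algebra by coinduction (§3) is a standard method for algebras of Cartan type. Separating subspaces by ranks (§6) follows the idea of the gadgets in [FGS].

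## 2. The algebras $L(s)$

Assume $n\ge4$. Write $O=\bigoplus O_j$ for the grading, $\mathfrak m$ for the maximal ideal, and $f(0)$ for the constant term of $f$. Every element of $\mathfrak m$ has square zero. The Poisson bracket is
$$\{f,h\}=H_f(h)=\sum_i(\partial_{x_i}f\,\partial_{y_i}h+\partial_{y_i}f\,\partial_{x_i}h).$$
It restricts to the symplectic form on $V$, and its centre is $k$.

Call an operator $D$ on $O$ a *generator* if
$$D(fh)=D(f)h+fD(h)+\{f,h\}.\tag{1}$$
Two generators differ by a derivation of $O$. If $D^2=0$, applying $D$ to (1) gives
$$[D,H_f]=H_{Df}.\tag{2}$$
The operator $\Delta$ is a generator and $\Delta^2=0$. If $g\in\operatorname{GSp}(V)$ has multiplier $\mu$, then $\Delta g=\mu g\Delta$.

For $n=1$, the homology of $\Delta$ has basis $x_1,y_1$. The Künneth formula therefore gives, for all $n$,
$$\ker\Delta=\Delta O\oplus S,\qquad \dim\Delta O=(4^n-2^n)/2.\tag{3}$$
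Call a monomial *isotropic* if it is divisible by no $x_iy_i$. By (3), isotropic monomials of degree at most 3 lie in $\Delta O$.

Fix $s\in S$ and put $\rho=1+s$, so that $\rho^2=1$. Define the operator
$$\delta=\delta_s=\rho\Delta\rho=\Delta+\rho H_s,$$
and put $L=\delta O=\rho\,\Delta O$. Then $\delta$ is a generator with $\delta^2=0$. For $f,h\in L$, equation (1) gives $\{f,h\}=\delta(fh)$. Hence $L$ is a Lie subalgebra of $(O,\{\,,\})$.

Multiplication by $\rho$ identifies $L$ with the algebra $L(s)$ of Theorem C. We work with this copy of $L(s)$.

Assume now that $s\ne0$. Then $\rho\notin\Delta O$, so $L\cap k=0$.

The *leading term* of $f\notin k$ is the lowest nonzero homogeneous component of $f-f(0)$. If $f,h$ have leading terms $f_i\in O_i$ and $h_j\in O_j$, then
$$\{f,h\}\equiv\{f_i,h_j\}\pmod{\mathfrak m^{i+j-1}}.$$
Each nonzero homogeneous $b\in\Delta O$ of positive degree is the leading term of $\rho b\in L$. In particular, $L$ generates $O$ as a unital associative algebra.

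**Lemma 2.1.**
(a) The operators $H_q|_V$, for isotropic quadratic monomials $q$, generate $\operatorname{End}V$.
(b) A subspace of $\mathfrak m$ stable under $H_L=\{H_f:f\in L\}$ is zero.

*Proof.* (a) Put $\bar x_i=y_i$ and $\bar y_i=x_i$. If the variables $a,b,c$ have distinct indices, then $H_{ab}H_{\bar bc}$ sends $\bar c$ to $a$ and kills the other variables. These matrix units generate $\operatorname{End}V$.

(b) A nonzero homogeneous element of positive degree has a nonzero partial derivative. So for each nonzero $f\in\mathfrak m$, some $H_{\rho v}$ with $v\in V$ lowers the order of vanishing of $f$ by exactly one. Repeating this leaves $\mathfrak m$. ∎

**Proposition 2.2.** $L$ is simple.

*Proof.* Let $\int f$ be the coefficient of $\prod x_iy_i$ in $f$. The form $\int fh$ on $O$ is nondegenerate. Partial derivatives and multiplication operators are self-adjoint for it, so $\delta$ is self-adjoint.

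Hence $(\delta f,b)=\int fb$ is a well-defined, nondegenerate symmetric form on $L$. It is invariant because $(\{a,b\},c)=\int abc$. For any ideal $I$, it follows that $I^\perp$ is an ideal and $\{I,I^\perp\}=0$.

Let $I\ne0$ be an ideal. Applying operators $H_{\rho v}$ gives an element of $I$ with nonzero linear part. Applying the $H_{\rho q}$ and using Lemma 2.1(a), we see that every vector of $V$ is the linear part of an element of $I$.

Suppose also that $I^\perp\ne0$. Choose $f\in I$ and $f'\in I^\perp$ with linear parts $y_1$ and $y_2$. Then $\{\{\rho x_1x_2x_3,f\},f'\}$ has linear part $x_3$, contradicting $\{I,I^\perp\}=0$. Thus $I=L$. The same computation shows that $L$ is nonabelian. ∎

## 3. The Lie algebra determines the spinor

Put $u_i=x_iy_i$, and let $e_b$ denote the $b$-th elementary symmetric polynomial. Set $B=\Delta O\cap(O_1+O_2+O_3)$.

**Lemma 3.1.** If $0\ne h\in O_j$ and $1\le j\le2n-3$, then $H_h:B\to O$ has rank greater than $2n$.

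*Proof.* The lines $kh$ with rank at most $2n$ form a closed $\operatorname{Sp}(V)$-stable subset of $\mathbb P(O_j)$. If it is nonempty, it contains a line fixed by the standard Borel subgroup.

The weight of that line is dominant, so $h=x_1\cdots x_a\,p(u_{a+1},\dots,u_n)$ with $p$ homogeneous and multilinear. The vector $h$ is fixed by a Borel subgroup of the symplectic group on the indices $>a$. It is therefore fixed by that whole group, so $p$ is symmetric. We may assume
$$h=x_1\cdots x_a\,e_b(u_{a+1},\dots,u_n),\qquad 0\le b\le n-a.$$

Distinct isotropic monomials have distinct weights. It thus suffices to find more than $2n$ isotropic monomials $w$ of degree 1, 2 or 3 with $\{h,w\}\ne0$.

*Case $a=0$.* Here $1\le b\le n-2$. All $2n$ variables work. So does $w=x_1x_2x_3$, because $\{h,w\}=3w\,e_{b-1}(u_4,\dots,u_n)\neq0$.

*Case $a\ge1$.* The monomials $y_i$ for $i\le a$, and $y_iy_l$ for $i<l\le a$, work. So does $y_iz$, where $i\le a$ and $z$ is a variable of index $>a$. Indeed,
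$$\{h,y_iz\}=z\,\partial_{x_i}h+y_i\,\partial_{\bar z}h.$$
Only the second term involves $y_i$. The first term is nonzero if $b<n-a$, and the second is nonzero if $b>0$.

This gives $a(a+1)/2+2a(n-a)$ monomials. That function is concave in $a$ and exceeds $2n$ at $a=2$ and at $a=n$, which settles $a\ge2$. For $a=1$ it equals $2n-1$. In that case add $x_2,y_2$ if $b>0$, and add $y_1x_2x_3,\ y_1x_2y_3$ if $b=0$. ∎

Let $L_0\subset L$ consist of the elements with zero linear part. It has codimension $2n$.

**Lemma 3.2.** The elements $f\in L$ with $\operatorname{rank}(\operatorname{ad}f)\le2n$ form a line, and its centralizer is $L_0$.

*Proof.* Put $t=\Delta(u_1\cdots u_n)=e_{n-1}(u_1,\dots,u_n)$. Then $t=\rho t\in L$.

An element of $L_0$ has the form $f\equiv b_0+b_2\pmod{\mathfrak m^3}$, with $b_0\in k$ and $b_2\in O_2\cap\Delta O$. We have $\int tb_2=\int u_1\cdots u_n\,\Delta b_2=0$, so $tb_2=0$. Hence $\{t,f\}=\delta(tf)=\delta(b_0t)=0$. Since $H_t$ is injective on $V$, the centralizer of $t$ is exactly $L_0$.

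Conversely, suppose $f\ne0$ and $\operatorname{rank}(\operatorname{ad}f)\le2n$. Let $h$ be the leading term of $f$. If $b_\alpha\in B$ are homogeneous and the $\{h,b_\alpha\}$ are linearly independent, then so are the $\{f,\rho b_\alpha\}$. Lemma 3.1 therefore gives $f\in k+\mathfrak m^{2n-2}$.

The degree $n$ component of $\rho f\in\Delta O$ is $f(0)s$, so $f(0)=0$ by (3). Thus $f=\rho f\in\Delta O\cap\mathfrak m^{2n-2}=kt$. ∎

We use primes for the objects attached to a second spinor $s'$.

**Proposition 3.3.** Let $s,s'\neq0$. Every isomorphism $\theta:L\to L'$ has the form $\lambda\varphi|_L$, where $\lambda\in k^\times$ and $\varphi$ is an automorphism of the associative algebra $O$ with $\varphi\delta\varphi^{-1}=\lambda\delta'$.

*Proof.* **Step 1: recovering $O$.** Let $\mathcal L\subset\operatorname{Der}O$ be the restricted subalgebra generated by $H_L\cong L$. It normalizes $H_L$.

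It also acts faithfully on $H_L$. Indeed, suppose a derivation centralizes $H_L$. Its lowest homogeneous component commutes with all partial derivatives, so it equals $H_v$ for some $v\in V$. It also commutes with the $H_q$ of Lemma 2.1(a), so $v=0$.

Thus $\mathcal L$ is identified with the restricted subalgebra of $\operatorname{Der}L$ generated by $\operatorname{ad}L$.

The restricted subalgebra $\mathcal L_0=\{D\in\mathcal L:D\mathfrak m\subset\mathfrak m\}$ has codimension $2n$. We have $\mathcal L=H_L+\mathcal L_0$ and $H_L\cap\mathcal L_0=H_{L_0}$. By Lemma 2.1(a), $\mathcal L_0$ is the normalizer of $H_{L_0}$ in $\mathcal L$. By Lemma 3.2, $\theta$ therefore extends to an isomorphism of restricted pairs $(\mathcal L,\mathcal L_0)\to(\mathcal L',\mathcal L'_0)$.

Let $u(\mathcal L)$ be the restricted enveloping algebra, and put
$$C=\{\ell\in u(\mathcal L)^*:\ell(\mathcal L_0\,u(\mathcal L))=0\}.$$
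This is an algebra under convolution, and $\mathcal L$ acts on it by $(D\ell)(u)=\ell(uD)$. The PBW theorem gives $\dim C=2^{2n}$.

The map $O\to C$ given by $f\mapsto\big(u\mapsto(uf)(0)\big)$ is an equivariant algebra homomorphism. It is injective by Lemma 2.1(b), hence bijective. Since $C$ depends only on the restricted pair, there is an automorphism $\varphi$ of $O$ with
$$\varphi H_f\varphi^{-1}=H_{\theta f}\qquad(f\in L).$$

**Step 2: recovering the bracket.** Both $\{\,,\}$ and $\{a,b\}'=\varphi\{\varphi^{-1}a,\varphi^{-1}b\}$ are $H_{L'}$-invariant biderivations of $O$. Their constant terms define nondegenerate forms on $\mathfrak m/\mathfrak m^2=V$ that are invariant under the $H_q$. By Lemma 2.1(a), these forms are proportional.

So for some $\lambda\ne0$, all values of $\{\,,\}'-\lambda\{\,,\}$ lie in $\mathfrak m$. The span of these values is $H_{L'}$-stable, so it is zero by Lemma 2.1(b). Thus $\varphi\{a,b\}=\lambda\{\varphi a,\varphi b\}$, and $H_{\theta f}=H_{\lambda\varphi f}$.

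The Lie homomorphisms $\theta,\lambda\varphi:L\to O$ therefore agree modulo the centre $k$. Since $L$ is perfect, they are equal.

**Step 3: recovering $\delta$.** Both $\lambda^{-1}\varphi\delta\varphi^{-1}$ and $\delta'$ are generators that vanish on $L'=\varphi L$. Their difference is a derivation vanishing on a generating set of $O$, so it is zero. ∎

The *linear part* of an automorphism $\varphi$ of $O$ is the map $g$ it induces on $\mathfrak m/\mathfrak m^2=V$.

**Lemma 3.4.** Let $s,s'\in S$ be arbitrary. Suppose $\varphi\delta_s\varphi^{-1}=\lambda\delta_{s'}$ with $\lambda\in k^\times$. Then $g\in\operatorname{GSp}(V)$, its multiplier is $\lambda^{-1}$, and $s'=g*s$.

*Proof.* Equation (1) gives $\varphi\{a,b\}=\lambda\{\varphi a,\varphi b\}$, which proves the first two claims.

The operator $\Psi=\rho'\varphi\rho$ satisfies $\Psi\Delta=\lambda\Delta\Psi$ and $\Psi(1+s)=1+s'$. Since $1\in\Delta O$, we get
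$$\Psi(s)+s'=\Psi(1)+1\in\Delta O.$$
Taking the degree $n$ component gives $g(s)+s'\in\Delta O$. ∎

This proves the "only if" direction of Theorem C(1).

## 4. A normal form, and the proof of Theorem C

Let $\mathcal B$ be the set of generators $D$ with $D^2=0$ and $(D+\Delta)O\subset\mathfrak m^{n-1}$. It contains every $\delta_s$. Put
$$M=\{1+H_w:w\in\mathfrak m^{n+2}\}.$$

For $w,w'\in\mathfrak m^{n+2}$, counting degrees gives $H_wH_{w'}=0$ and $H_w(a)H_w(b)=0$. Also $\{H_wa,H_wb\}=0$, since this element lies in $O_{2n}$ and $\int$ vanishes on brackets. So $M$ is a group of Poisson automorphisms with trivial linear part. It acts on $\mathcal B$, and (2) gives
$$(1+H_w)D(1+H_w)^{-1}=D+(1+H_w)H_{Dw}.\tag{4}$$

**Lemma 4.1.** Every $D\in\mathcal B$ has the form $\Delta+H_h+(\text{terms of higher degree})$, with $h\in O_n\cap\ker\Delta$ possibly zero. If $\sigma(D)\in S$ is the class of $h$, then $D$ is $M$-conjugate to $\delta_{\sigma(D)}$.

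*Proof.* Take distinct $D,D'\in\mathcal B$. Let $E$ be the lowest homogeneous component of the derivation $D+D'$. Then $E(V)\subset O_{r-1}$ for some $r\ge n$.

The lowest component of the equation $D^2+D'^2=0$ is $[\Delta,E]=0$. By (1), $E$ is then a derivation of the bracket. Applying this to pairs of variables shows that the form
$$\sum_i\big(E(y_i)\,dx_i+E(x_i)\,dy_i\big)$$
is closed.

By the Künneth formula, the first de Rham cohomology of $O$ is spanned by the forms $x_i\,dx_i$ and $y_i\,dy_i$. Our form has coefficients of degree at least 3, so it is exact. Hence $E=H_h$ for some $h\in O_r$, and (2) gives $\Delta h=0$.

Taking $D'=\Delta$ proves the first claim.

Now take $D'=\delta_{\sigma(D)}$. Then $h=\Delta w$ for some $w\in O_{r+2}$. This holds by (3) if $r>n$, and by the choice of $D'$ if $r=n$. By (4), conjugating $D$ by $1+H_w$ removes $E$, changes only higher terms otherwise, and preserves $\sigma(D)$. After finitely many steps we reach $D'$. ∎

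**Proof of Theorem C(1).** Suppose $s'=g*s$, and let $\mu$ be the multiplier of $g$. The operator
$$\mu g\delta g^{-1}=\Delta+g(\rho)H_{g(s)}$$
lies in $\mathcal B$ and has invariant $\sigma=s'$. By Lemma 4.1, some $\varphi\in Mg$ satisfies $\varphi\delta\varphi^{-1}=\mu^{-1}\delta'$. Then $\mu^{-1}\varphi:L\to L'$ is an isomorphism. ∎

**Proof of Theorem C(2).** Let $\mathcal A$ be the group of automorphisms $\varphi$ of $O$ such that $\varphi\delta\varphi^{-1}=\lambda\delta$ for some $\lambda\ne0$.

The homomorphism $\mathcal A\to\operatorname{Aut}L$, $\varphi\mapsto\lambda\varphi|_L$, is surjective by Proposition 3.3. An element $\varphi$ of its kernel commutes with $H_L$, so $(\varphi-1)O=0$ by Lemma 2.1(b). The homomorphism is therefore bijective.

The automorphism $\lambda\varphi|_L$ acts on $L/L_0=V$ as $\lambda g$, which has multiplier $\lambda$. So sending it to $g$ defines a morphism of algebraic groups $\operatorname{Aut}L\to\operatorname{Stab}(s)$. This morphism is surjective by the proof of (1).

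The kernel corresponds to $N=\{\varphi\in\mathcal A:g=1\}$, which is unipotent. It remains to prove that $N$ is connected.

Let $U$ be the group of Poisson automorphisms $\varphi$ with trivial linear part such that $\varphi\Delta\varphi^{-1}\in\mathcal B$. It preserves $\mathcal B$, contains $N$, and contains $M$ as a normal subgroup. Conjugation by the dilations $v\mapsto cv$ preserves $U$ and contracts it to $1$ as $c\to0$. Thus $U$ is connected.

For $\varphi\in U$, Lemma 4.1 shows that $\varphi\delta\varphi^{-1}$ is $M$-conjugate to some $\delta_{s'}$. Lemma 3.4 gives $s'=s$. Hence $U=MN$, and $N$ maps onto the connected group $U/M$.

By (4), the kernel $N\cap M$ is the vector group $\{1+H_w:w\in\mathfrak m^{n+2},\ \delta w=0\}$. It is connected, so $N$ is connected. ∎

**Proof of Corollary D.** We have $\dim S=2^n$ and $\dim\operatorname{GSp}(V)=2n^2+n+1$, which gives the first claim.

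If $s$ is defined over $\mathbb F_q$, then so is $L(s)$. An isomorphism over $\mathbb F_q$ yields $g\in\operatorname{GSp}_{2n}(\mathbb F_q)$ through its action on $L/L_0$. This group has order less than $(q-1)q^{2n^2+n}$, and there are $q^{2^n}-1$ nonzero spinors over $\mathbb F_q$. So there are at least $q^e$ orbits. ∎

## 5. From trilinear forms to spinors

Let $X=\langle x_1,\dots,x_n\rangle$, and let $P\subset\operatorname{GSp}(V)$ be its stabilizer. Write $z_I=\prod_{i\in I}y_i\prod_{i\notin I}x_i$ for the monomial basis of $S$. For an alternating trilinear form $\tau$ on $X$, put
$$s_\tau=\sum_{i<j<l}\tau(x_i,x_j,x_l)^2\,z_{\{i,j,l\}}.$$

Call $\tau$ *thick* if it does not vanish identically on any subspace of codimension at most 6. A *similarity* from $\tau$ to $\tau'$ is an element $g\in\operatorname{GL}(X)$ with $\tau'(g\cdot,g\cdot,g\cdot)=a(g)\tau$ for some $a(g)\in k^\times$. Let $\Gamma_\tau$ be the group of similarities from $\tau$ to itself.

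**Proposition 5.1.** Let $\tau,\tau'$ be thick, and suppose $3\nmid n$.

(a) The spinors $s_\tau,s_{\tau'}$ lie in the same $\operatorname{GSp}(V)$-orbit if and only if $\tau,\tau'$ are similar.

(b) Restriction to $X$ gives a surjection $\operatorname{Stab}(s_\tau)\to\Gamma_\tau$. If a closed connected solvable subgroup $K\subset\Gamma_\tau$ contains the scalars, then its preimage is connected and solvable.

*Proof.* **Clifford operators.** For $v\in V$, the operator $c(v)=vH_v$ commutes with $\Delta$, because $[\Delta,v]=H_v$ and $H_v^2=0$. So it acts on $S$. If $g$ has multiplier $\mu$, then $g\,c(v)g^{-1}=\mu^{-1}c(gv)$.

We have $c(\lambda v)=\lambda^2c(v)$ and $c(v+w)=c(v)+c(w)+H_{vw}$. If $\{v,w\}=0$ and $\Delta f=0$, then $H_{vw}f=\Delta(vwf)$. So $c$, acting on $S$, is additive on every Lagrangian subspace.

On the basis $z_I$, the operator $c(x_i)$ deletes $i$ from $I$, and $c(y_i)$ inserts it. Each gives zero when this is impossible.

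For a Lagrangian $F$, let $S_{\le3}(F)$ be the subspace killed by all products of four operators $c(v)$ with $v\in F$. Let $F_J$ be spanned by the $y_j$ with $j\in J$ and the $x_j$ with $j\notin J$. Then
$$S_{\le3}(F_J)=\langle z_I:|I\triangle J|\le3\rangle.$$

For $h\in S_{\le3}(X)$, define an alternating trilinear form $\tau_h$ on $X$ by
$$c(v_1)c(v_2)c(v_3)h=\tau_h(v_1,v_2,v_3)^2\,z_\emptyset.$$
Then $\tau_{s_\tau}=\tau$. For $g\in P$ with multiplier $\mu$,
$$\tau_{g*h}(gv_1,gv_2,gv_3)^2=\mu^3\det(g|_X)\,\tau_h(v_1,v_2,v_3)^2.\tag{5}$$

**The spinor $s_\tau$ determines $X$.** Suppose $s_\tau\in S_{\le3}(F)$ for a Lagrangian $F\ne X$. Choose $g\in P$ with $gF=F_J$, where $J\ne\emptyset$, and put $h=g*s_\tau$. By (5), $\tau_h$ is thick.

Every three-element set $I$ occurring in $h$ satisfies $|I\triangle J|\le3$, that is, $|J|\le2|I\cap J|$. Hence $|J|\le6$, and every such $I$ meets $J$. So $\tau_h$ vanishes on $\langle x_i:i\notin J\rangle$, a contradiction.

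It follows that any element carrying $s_\tau$ to $s_{\tau'}$ lies in $P$. By (5), it restricts to a similarity.

**Lifting similarities.** Let $(g,\mu)\in P$ act as $g$ on $X$ and as $\mu(g^{-1})^{\mathsf T}$ on $\langle y_1,\dots,y_n\rangle$. These elements form a Levi subgroup. They commute with the one-parameter subgroup $\eta(\gamma)=(\gamma\,\mathrm{id},1)$, so they preserve its weight space $\langle z_I:|I|=3\rangle$.

By (5), $(g,\mu)*s_\tau=s_{\tau'}$ holds exactly when $g$ is a similarity and $\mu^3\det g=a(g)^2$. Such a $\mu$ always exists. This proves (a) and the surjectivity in (b).

**The preimage of $K$.** The preimage $\widetilde K$ is solvable, because $P\to\operatorname{GL}(X)$ has solvable kernel. Since $\eta$ scales $s_\tau$, conjugation by $\eta$ preserves $\widetilde K$. It contracts $\widetilde K$ onto
$$\widetilde K_0=\{(g,\mu):g\in K,\ \mu^3\det g=a(g)^2\}.$$
The kernel of the surjection $\widetilde K_0\to K$ lies in the subgroup $\{(\gamma\,\mathrm{id},\mu):\mu^3\gamma^{n-6}=1\}$. This subgroup is connected because $3\nmid n$. Hence $\widetilde K_0$ and $\widetilde K$ are connected. ∎

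## 6. From algebras to trilinear forms

Let $A$ be an algebra on the space $k^d$. Adjoin a unit to obtain $R=k1\oplus A$, and let $\pi:R\to R$ be the projection onto $A$. Put
$$E=E_1\oplus\dots\oplus E_5,\qquad E_1=E_2=E_4=R,\qquad E_3=E_5=R^*.$$

Let $r=5d+15$. For $1\le\alpha\le5$, put $r_\alpha=2^{\alpha-1}r$, and choose a two-dimensional space $T_\alpha$ with a nonzero linear form $\ell_\alpha$. Set
$$G_\alpha=G_\alpha^-\oplus G_\alpha^+,\qquad G_\alpha^-=\operatorname{Sym}^{r_\alpha-1}T_\alpha,\qquad G_\alpha^+=(\operatorname{Sym}^{r_\alpha}T_\alpha)^*.$$
Finally, put $G=\bigoplus G_\alpha$, $Z=G\oplus E$ and $X=Z\oplus\bigoplus T_\alpha$. Then $n=\dim X=315d+950$, which is prime to 3.

Let $\tau=\tau_A$ be the alternating form whose only nonzero components, up to permuting the arguments, are the following.

| Arguments | Value |
|---|---|
| $(t,f,\xi)\in T_\alpha\times G_\alpha^-\times G_\alpha^+$ | $\xi(tf)$ |
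| $(a,b,\xi)\in E_1\times E_2\times E_3$ | $\xi(ab)$ |
| $(t,a,\xi)\in T_1\times E_1\times E_5$ | $\ell_1(t)\xi(a)$ |
| $(t,a,\xi)\in T_2\times E_2\times E_5$ | $\ell_2(t)\xi(a)$ |
| $(t,a,\xi)\in T_3\times E_4\times E_3$ | $\ell_3(t)\xi(a)$ |
| $(t,a,\xi)\in T_4\times E_4\times E_5$ | $\ell_4(t)\xi(a)$ |
| $(t,a,\xi)\in T_5\times E_4\times E_5$ | $\ell_5(t)\xi(\pi a)$ |

**Proposition 6.1.** The form $\tau_A$ is thick. The forms $\tau_A,\tau_{A'}$ are similar if and only if $A\cong A'$. There is a surjective homomorphism $\Gamma_{\tau_A}\to\operatorname{Aut}A$ whose kernel is connected, solvable, and contains the scalars.

*Proof.* **Ranks.** For $v\in X$, let $\operatorname{supp}v$ be the set of $\alpha$ for which the $T_\alpha$-component of $v$ is nonzero.

The restriction of $\tau(v,\cdot,\cdot)$ to $Z$ is the orthogonal sum of its restrictions to $E$ and to the $G_\alpha$. On $G_\alpha$ its rank is $2r_\alpha$ if $\alpha\in\operatorname{supp}v$, and 0 otherwise. Since $Z$ has codimension 10,
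$$0\le\operatorname{rank}\tau(v,\cdot,\cdot)-\sum_{\alpha\in\operatorname{supp}v}2r_\alpha\le\dim E+20<2r.$$
By uniqueness of binary expansions, the rank determines $\operatorname{supp}v$.

A subspace of codimension at most 6 contains some $v\notin Z$. The form $\tau(v,\cdot,\cdot)$ has rank greater than 12, so it does not vanish on that subspace. Thus $\tau$ is thick.

**Invariant subspaces.** Let $g$ be a similarity from $\tau_A$ to $\tau_{A'}$. It preserves supports, so it preserves $Z$ and each $T_\alpha+Z$.

Since $R$ is unital, the radical of $\tau|_Z$ is $Z_0=G\oplus E_4\oplus E_5$. Hence $g$ preserves $Z_0$ and the subspaces
$$K_\alpha=\{z\in Z_0:\tau(T_\alpha+Z,z,Z)=0\}.$$
Write $\widehat G_\alpha=\bigoplus_{\beta\ne\alpha}G_\beta$. The table gives
$$K_1=\widehat G_1\oplus E_4,\quad K_2=\widehat G_2\oplus E_4,\quad K_3=\widehat G_3\oplus E_5,\quad K_4=\widehat G_4,\quad K_5\cap G=\widehat G_5.$$
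Consequently $g$ preserves each of
$$G=K_4+(K_1\cap K_3),\qquad G_\alpha=G\cap\bigcap_{\beta\ne\alpha}K_\beta,$$
$$E=\{z\in Z:\tau(X,G,z)=0\},\qquad E_4=E\cap K_1,\qquad E_5=E\cap K_3.$$

For $0\ne t\in T_\alpha$, the radical of $\tau(t,\cdot,\cdot)|_{G_\alpha}$ is the line in $G_\alpha^+$ given by evaluation at the zero of $t$. Any $r_\alpha+1$ distinct such lines span $G_\alpha^+$, by the Vandermonde determinant. Since $g$ permutes these lines, it also preserves $G_\alpha^+$.

**Recovering $A$.** Put $h=g|_{E_4}\in\operatorname{GL}(R)$. Each of the last five rows of the table defines a pairing on $(E_4+E_5)\times E$, which $g$ preserves up to a nonzero scalar. We draw three conclusions.

- By the $T_4$ row, $g|_{E_5}$ is a multiple of $(h^{-1})^{\mathsf T}$.
- By the $T_5$ row, $h^{-1}\pi h$ is a multiple of $\pi$. Both are nonzero idempotents, so they are equal.
- By the $T_1,T_2,T_3$ rows, $g$ acts on $E/(E_4+E_5)=E_1\oplus E_2\oplus E_3$ diagonally, by multiples of $h$, $h$ and $(h^{-1})^{\mathsf T}$.

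The multiplication row now gives $h(a)\cdot'h(b)=\gamma\,h(ab)$ for some $\gamma\ne0$. Thus $\gamma^{-1}h:R\to R'$ is an algebra isomorphism commuting with $\pi$. It restricts to an isomorphism $\kappa(g):A\to A'$.

Conversely, extend an isomorphism $A\to A'$ unitally to $R$, contragrediently to $R^*$, and by the identity on $G$ and the $T_\alpha$. This carries $\tau_A$ to $\tau_{A'}$.

Since $h(1)=\gamma1$, the map $\kappa$ is a morphism. For $A=A'$ we obtain a surjective homomorphism $\kappa:\Gamma_\tau\to\operatorname{Aut}A$. Its kernel $K$ consists of the elements acting on $E_4$ by scalars.

**The kernel.** Assign weights as follows:

- weight $0$ to $E_1,E_2,E_3$ and all $G_\alpha^-$;
- weight $-1$ to $E_4,E_5$;
- weight $1$ to $T_1,T_2,T_3$, and weight $2$ to $T_4,T_5$;
- minus the weight of $T_\alpha$ to $G_\alpha^+$.

These weights define a one-parameter subgroup of $K$. By the invariant subspaces found above, every off-diagonal block of an element of $K$ strictly lowers the weight. So conjugation by this subgroup contracts $K$ onto its block-diagonal subgroup $K_{\rm diag}$, and the projection $K\to K_{\rm diag}$ has connected unipotent kernel.

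An element of $K_{\rm diag}$ acts on the $E_i$ by five nonzero scalars. It acts on each $T_\alpha$ by a map that multiplies $\ell_\alpha$ by a factor determined by those scalars. All such choices occur: act naturally on $G_\alpha^\pm$ and then rescale $G_\alpha^+$. These choices form a connected solvable group.

Finally, consider an element of $K_{\rm diag}$ acting trivially on $E$ and all $T_\alpha$. It fixes each of the infinitely many radical lines in $G_\alpha^+$, so it is scalar on $G_\alpha^+$. It acts by the inverse scalar on $G_\alpha^-$. Such elements form a torus of dimension 5. Therefore $K_{\rm diag}$ and $K$ are connected and solvable. ∎

**Proof of Theorem A.** Identify $X$ with $\langle x_1,\dots,x_n\rangle$ using the standard, monomial and dual bases of its summands, with each $\ell_\alpha$ a coordinate function. Put $L_A=L(s_{\tau_A})$.

Parts (1) and (2) follow by combining Theorem C with Propositions 5.1 and 6.1. For (3), each coefficient of $s_{\tau_A}$ is either $0$, $1$, or the square of a structure constant of $A$. The bracket in Theorem C is affine-linear in $s$ and defined over $\mathbb F_2$. ∎

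**Proof of Corollary B.** (1) Given square matrices $M_1,M_2$ of size $m$, define $A=ke\oplus k^m$ by
$$e^2=e,\qquad ew=M_1w,\qquad we=M_2w,\qquad ww'=0.$$
The subspace $k^m$ is the set of elements of square zero, and any isomorphism fixes $e$ modulo this subspace. Hence two such algebras are isomorphic exactly when the pairs are simultaneously similar. Now apply Theorem A. Taking square roots of the matrix entries first makes the reduction affine-linear, and does not affect which pairs are similar.

Simple Lie algebras correspond bijectively to noncommutative simple finite group schemes of height one [Vi]. This gives the statement on group schemes.

(2) Gordeev and Popov [GP] proved that every linear algebraic group over an algebraically closed field is the automorphism group of a finite-dimensional algebra. Apply Theorem A(2). ∎

## 7. Counterexamples to the Zassenhaus conjecture

We prove Theorem E. The construction is in the style of Melikian and Brown [Br]. The claim here is the outer action of $\mathfrak{sl}_3$; I do not claim that the underlying Lie algebras are new.

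Let $R=\mathcal O(2;(a,b))$ be the divided power algebra of dimension $2^{a+b}$, where $a,b\ge1$. The Witt algebra $W=R\partial_1\oplus R\partial_2$ is simple, also in characteristic 2 [SF, §4.2].

In this section put $H_f=\partial_2(f)\partial_1+\partial_1(f)\partial_2$ and $\{f,g\}=H_f(g)$. The subspace $R'=\operatorname{div}W$ has codimension 1 in $R$. It contains $1$ and every $\{f,g\}=\operatorname{div}(gH_f)$.

Let $U=k^3$, with its cross products $U\times U\to U^*$ and $U^*\times U^*\to U$. Define
$$\mathfrak z=W\oplus(U\otimes R/k)\oplus(U^*\otimes R'),\qquad\dim\mathfrak z=2^{a+b+3}-6.$$
Extend the bracket of $W$ to an alternating product by
$$\begin{aligned}
[D,u\otimes f]&=u\otimes Df,&[D,\phi\otimes p]&=\phi\otimes\operatorname{div}(pD),\\
[u\otimes f,v\otimes g]&=(u\times v)\otimes\{f,g\},&[\phi\otimes p,\psi\otimes q]&=(\phi\times\psi)\otimes pq,\\
[u\otimes f,\phi\otimes p]&=\phi(u)\,pH_f.
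\end{aligned}$$

**Jacobi identity.** The first line makes $\mathfrak z$ a $W$-module. The other three products are $W$-equivariant, because $[D,H_f]=H_{Df}+\operatorname{div}(D)H_f$ and $2\operatorname{div}(D)=0$. This settles all triples with an entry in $W$.

Four types of triples remain. We use $(u\times v)\times\phi=\phi(u)v+\phi(v)u$ and its dual.

- For $u\otimes f,\ v\otimes g,\ w\otimes h$, the Jacobi sum is a multiple of $\{f,g\}H_h+\{g,h\}H_f+\{h,f\}H_g$. Each coefficient of this vector field is a $3\times3$ determinant with a repeated row, so it vanishes.
- For $\phi\otimes p,\ \psi\otimes q,\ \chi\otimes r$, the sum is a multiple of $rH_{pq}+pH_{qr}+qH_{rp}=0$.
- For $u\otimes f,\ v\otimes g,\ \phi\otimes p$, the sum is $\big((u\times v)\times\phi+\phi(u)v+\phi(v)u\big)\otimes p\{f,g\}=0$.
- For $\phi\otimes p,\ \psi\otimes q,\ u\otimes f$, the sum is $\big((\phi\times\psi)\times u+\phi(u)\psi+\psi(u)\phi\big)\otimes\{f,pq\}=0$.

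**Simplicity.** Let $I\ne0$ be an ideal. We first show that its projection to $W$ is nonzero. Otherwise, write $z\in I$ as $\sum u_i\otimes f_i+\sum\phi_i\otimes p_i$, using dual bases. The $W$-components of $[z,\phi_i\otimes1]$ and $[z,u_i\otimes x_1]$ are $H_{f_i}$ and $p_i\partial_2$. Both must vanish, so $z=0$.

Hence the simple $W$-module $W$ is a composition factor of $I$. All composition factors of the $W$-module $\mathfrak z/W$ have smaller dimension. So $I\cap W\ne0$, and $I\supset W$. Then $I\supset[W,\mathfrak z]=\mathfrak z$.

**Outer derivations.** The cross products and the pairing are $\mathfrak{sl}(U)$-invariant. So $\mathfrak{sl}(U)$ acts faithfully on $\mathfrak z$ by derivations vanishing on $W$. If one of them equals $\operatorname{ad}z$, then $z$ is $W$-invariant. None of the three summands has a nonzero invariant:

- $W$ has zero centre.
- If $Wf\subset k$, then each ideal $R\,\partial_if$ lies in $k$ and is therefore zero. So $f\in k$.
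- If $\operatorname{div}(pD)=0$ for all $D$, then taking $D=\partial_i$ gives $p\in k$, and taking $D=x_1\partial_1$ gives $p=0$.

Thus $z=0$, and $\mathfrak{sl}_3(k)$ embeds in $\operatorname{Out}(\mathfrak z)$. Taking $a+b=m-3$ proves Theorem E. ∎

These arguments do not decide whether the classification is wild in characteristic 3. Nor do they decide whether, in characteristic 2, every Lie algebra embeds in $\operatorname{Out}(L)$ for some simple $L$.

## References

- [BGLL] S. Bouarroudj, P. Grozman, A. Lebedev, D. Leites, *Derivations and central extensions of symmetric modular Lie algebras and superalgebras*, SIGMA 19 (2023), 032.
- [BGLLS] S. Bouarroudj, P. Grozman, A. Lebedev, D. Leites, I. Shchepochkina, *Simple vectorial Lie algebras in characteristic 2 and their superizations*, SIGMA 16 (2020), 089.
- [BMP] D. Burde, W. Moens, P. Páez-Guillán, *Counterexamples to the Zassenhaus conjecture on simple modular Lie algebras*, arXiv:2209.14822.
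- [Br] G. Brown, *Families of simple Lie algebras of characteristic two*, Comm. Algebra 23 (1995).
- [CK] S.-J. Cheng, V. Kac, *Generalized Spencer cohomology and filtered deformations of Z-graded Lie superalgebras*, arXiv:math/9805039.
- [CSS] D. Cushing, G. Stagg, D. Stewart, *A Prolog assisted search for new simple Lie algebras*, arXiv:2207.01094.
- [EM] B. Eick, T. Moede, *Computing subalgebras and $\mathbb Z_2$-gradings of simple Lie algebras over finite fields*, arXiv:2205.03155.
- [FGS] V. Futorny, J. Grochow, V. Sergeichuk, *Wildness for tensors*, Linear Algebra Appl. 566 (2019).
- [GGRZ] A. Grishkov, H. Guzzo Jr., M. Rasskazova, P. Zusmanovich, *On simple 15-dimensional Lie algebras in characteristic 2*, arXiv:2104.01400.
- [Go] R. Gow, *Contraction of exterior powers in characteristic 2 and the spin module*, Geom. Dedicata 64 (1997).
- [GP] N. Gordeev, V. Popov, *Automorphism groups of finite dimensional simple algebras*, Ann. of Math. 158 (2003), 1041–1065.
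- [KKC] A. Kondrateva, M. Kuznetsov, N. Chebochko, *Non-alternating Hamiltonian Lie algebras in characteristic 2. I*, arXiv:1812.11213.
- [KL] Yu. Kochetkov, D. Leites, *Simple Lie algebras in characteristic 2 recovered from superalgebras and on the notion of a simple finite group*, Contemp. Math. 131 (1992).
- [PS] A. Premet, H. Strade, *Classification of finite dimensional simple Lie algebras in prime characteristics*, arXiv:math/0601380.
- [SF] H. Strade, R. Farnsteiner, *Modular Lie Algebras and Their Representations*, Marcel Dekker, 1988.
- [Sk] S. Skryabin, *The normal shapes of the symplectic and contact forms over algebras of divided powers*, arXiv:1906.11496.
- [Vi] F. Viviani, *Simple finite group schemes and their infinitesimal deformations*, arXiv:0811.2668.
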